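\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hd}{\mathcal H_{(d)}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\ii}{\mathrm i}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}

\begin{document}

\title{Continuation without condition length:\\
zeros of holomorphic maps in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Smale's 17th problem was solved by continuation. The cost of continuation has been bounded through the conditioning of the path being followed, which is good only on the average. We show that continuation can be carried out without any condition number, and for arbitrary holomorphic maps. Our main result, Theorem~\ref{thm:main}, is a deterministic algorithm for bounded holomorphic families of $n$ equations in $n$ unknowns, given by a black box. It carries an approximate solution from one parameter value to another, or out to the boundary of the domain, in worst-case time polynomial in $n$ and in the number of digits required. The real analogue needs exponentially many evaluations. Theorem~\ref{thm:min} deduces polynomial-time versions of the minimum modulus principle and of Rouch\'e's theorem in several variables. Theorem~\ref{thm:poly} treats polynomial systems, including sparse systems with a common support and exponents written in binary. The algorithm may change branches. Theorem~\ref{thm:hard} shows that the endpoint of a prescribed branch is PSPACE-hard to compute, already for the linear homotopy from the Shub--Smale starting pair.
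\end{abstract}

\section{Introduction}

A continuation method places an equation in a one-parameter family, one member of which has a known solution, and transports that solution along the family. For complex polynomial systems the cost of doing so is understood in terms of conditioning. We first summarize this, in the notation of Armentano, Beltr\'an, B\"urgisser, Cucker and Shub~\cite{ABBCS}.

Let $\hd$ be the space of systems $f=(f_1,\dots,f_n)$ of homogeneous polynomials in $X_0,\dots,X_n$ of degrees $d_1,\dots,d_n\ge1$, with the Weyl norm. Write $N$ for its dimension, $D=\max_i d_i$, and $\Sigma$ for the set of systems having a singular zero. The condition number of $f$ at a zero $\zeta$ with $\|\zeta\|=1$ is
\[
 \mu(f,\zeta)=\|f\|\,\big\|(Df(\zeta)|_{\zeta^\perp})^{-1}\diag(\sqrt{d_i})\big\| .
\]
An \emph{approximate zero} is a point from which projective Newton iteration converges quadratically from the first step. Let $f_t$ run along a great circle in the unit sphere of $\hd$, and let $\zeta_t$ be a continuous family of zeros. By Shub~\cite{Shub}, an approximate zero of $f_1$ is obtained from $\zeta_0$ in at most
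\begin{equation}\label{eq:length}
 1+CD^{3/2}\int_0^1\mu(f_t,\zeta_t)\,\|(\dot f_t,\dot\zeta_t)\|\,dt
 \ \le\ 1+C'D^{3/2}\int_0^1\mu^2(f_t,\zeta_t)\,\|\dot f_t\|\,dt
\end{equation}
Newton steps. The first integral is the \emph{condition length}. An explicit algorithm achieving the second bound is given in~\cite{BC}.

These integrals can be exponentially large or infinite, so polynomial bounds have come from averaging. Beltr\'an and Pardo~\cite{BP} bounded the average number of steps from a random starting pair by $O(D^{3/2}nN)$, and \cite{ABBCS} lowered this to $O(D^{3/2}nN^{1/2})$. B\"urgisser and Cucker~\cite{BC} gave a smoothed analysis. Lairez removed the randomization~\cite{L17}, completing the solution of Smale's 17th problem~\cite{Smale00}, and later reached $\poly(n,D)$ steps on the average~\cite{L20}. B\"urgisser, Cucker and Lairez~\cite{BCL} treat random systems given by a black box, and Malajovich~\cite{Mal} develops the condition length for sparse systems. The worst case is recorded as open by Aldi, Gharibian and Rudolph~\cite{AGR}, who propose related problems as candidates for intractability.

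The topological reason why a solution survives along a family involves neither conditioning nor polynomials. It only requires that solutions do not leave the domain. It is natural to ask whether this hypothesis alone gives an efficient algorithm. Over the reals it does not: finding a Brouwer fixed point takes exponentially many evaluations~\cite{HPV} and is PPAD-complete for explicit maps~\cite{Pap}. For a class of proper maps that includes the holomorphic ones, Hirsch and Smale~\cite{HS} gave convergent algorithms, without a polynomial bound. We prove that for holomorphic maps the answer is yes.

Our domains are \emph{polyhedra}, by which we mean sets
\[
 \Om=\{x\in\C^n: s_j(x)>0,\ j=1,\dots,q\},\qquad s_j=1+\re\ell_j ,
\]
where the $\ell_j$ are complex linear forms with coefficients in $\mathbb Q[\ii]$ that span the dual of $\C^n$. The cube $|\re x_i|,|\im x_i|<1$ is an example. We put
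\[
 \Om_\ep=\{x: s_j(x)\ge\ep\text{ for all }j\},
\]
so $\Om\setminus\Om_\ep$ is a thin collar along the boundary. Throughout, $\ep\in(0,\frac12)$ is a negative power of $2$ and norms are Euclidean.

A holomorphic map is given by a \emph{black box}, which receives a rational point of the domain and a number $b$ in unary, and returns the value with error at most $2^{-b}$. Time is counted in bit operations and calls to the black box.

A \emph{chain} in an open set $U\subset\C$ is a list $t_0,\dots,t_\nu\in\mathbb Q[\ii]$ such that, for each $i\ge1$, the open disc with center $t_i$ and radius $2|t_i-t_{i-1}|>0$ lies in $U$. The number of links depends only on the geometry of $U$. For instance, $O(\log(1/\ep))$ links join $0$ and $1$ in the disc $|t|<1+\ep$.

\begin{theorem}[Continuation in polynomial time]\label{thm:main}
Let $\Om\subset\C^n$ be a bounded polyhedron and $t_0,\dots,t_\nu$ a chain in $U$. Let $H\colon U\times\Om\to\C^n$ be holomorphic, with $\|H\|\le1$ and $H(t_0,0)=0$. There is a deterministic algorithm that, given $\Om$, the chain, $\ep$ and a black box for $H$, returns a point $x\in\Om$ such that
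\begin{enumerate}
\item[\rm(a)] $\|H(t_\nu,x)\|\le\ep$, or
\item[\rm(b)] $x\notin\Om_\ep$ and $\|H(t,x)\|\le\ep$ for some $t\in U$.
\end{enumerate}
Its running time is bounded by a fixed polynomial in $\log(1/\ep)$ and the bit sizes of $\Om$ and of the chain.
\end{theorem}

\begin{remark}
The usual hypothesis of a continuation argument, that $\|H\|>\ep$ on $U\times(\Om\setminus\Om_\ep)$, rules out (b). Nothing else is assumed. The starting zero may be singular, and the zero set may have components of any dimension. A bound $\|H\|\le M$ is handled by rescaling, and enters the running time through $\log M$.
\end{remark}

The algorithm does not follow a real path. It moves close to the complex curve $H=0$ and climbs a plurisubharmonic potential, which rewards progress in $t$, penalizes singular points of the curve, and rewards approaching the boundary. The maximum principle prevents local maxima, but does not by itself give a rate. The difficulty is that a nearby singularity may limit the step length while being invisible in the low-order derivatives. We therefore add to the potential small, strictly subharmonic functions of the higher Taylor coefficients of the curve. Whichever coefficient limits the step then provides a gain of inverse polynomial size.

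Some ingredients are borrowed. The logarithmic barrier comes from interior-point methods~\cite{NN}. The use of power series along a homotopy curve appears in the path trackers of Telen, Van Barel and Verschelde~\cite{TVV} and of Guillemot and Lairez~\cite{GL}. The homotopy used in Section~\ref{sec:det} is the Newton homotopy of Smale~\cite{Smale81}, studied for systems in~\cite{HS,AS}.

Three limitations should be stated. The output has a small residual, and need not be close to an exact zero when the system is nearly singular. The exponent in the running time is large, and we have not tried to lower it. Finally, we do not settle the conjecture of Shub and Smale~\cite{SS} on the \emph{average} cost of the straight-line homotopy from their starting pair. Section~\ref{sec:hard} concerns its worst case.

\section{Proof of Theorem~\ref{thm:main}}

\subsection{Preliminaries}

We need two facts about functions of one complex variable.

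\begin{lemma}\label{lem:taylor}
Let $u$ be holomorphic on $|\tau|<2^{-P}$, with $|u|\le2^P$, and given by a black box. Its $k$th Taylor coefficient at $0$ can be computed with error $2^{-b}$ in time $\poly(k,P,b)$.
\end{lemma}

\begin{proof}
The quotient $(k!\,h^k)^{-1}\sum_{i=0}^k(-1)^{k-i}\binom ki u(ih)$ is an average of $u^{(k)}/k!$ over $[0,kh]$. If $kh\le2^{-P-1}$, Cauchy's estimate shows that it is within $h\,2^{\poly(k,P)}$ of the coefficient. An error $\eta$ in the values changes it by at most $(2/h)^k\eta$. Choose first $h$ and then $\eta$ of the form $2^{-\poly(k,P,b)}$.
\end{proof}

The second fact provides a circle on which every function of a family is under control and one of them varies noticeably.

\begin{lemma}\label{lem:circle}
Let $u_1,u_2,\dots$ be finitely many functions, holomorphic near the disc $|\tau|\le r$, vanishing at $0$ and bounded by $e^E$ on that disc. Suppose that $r|u_i'(0)|\ge4\delta$ for some $i$, where $0<\delta<1$. Let $\Lambda\ge2$ satisfy $\Lambda\ge2(E+\log(1/\delta))$. Then there is $\rho\in[\delta e^{-E}r,\ r/4]$ such that
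\begin{enumerate}
\item[\rm(i)] for every $i$, $|u_i|\le3\delta$ and $|u_i'|\le6\Lambda\delta/\rho$ on the disc $|\tau|\le\rho(1+\frac1{2\Lambda})$;
\item[\rm(ii)] for some $i$, the mean of $|u_i|^2$ on the circle $|\tau|=\rho$ is at least $\delta^2/(160\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal M(\rho)=\max_i\max_{|\tau|=\rho}|u_i(\tau)|$. This function is continuous and vanishes at $0$, and $\mathcal M(r/4)\ge\delta$ by Cauchy's estimate. Choose $\rho\le r/4$ with $\mathcal M(\rho)=\delta$. The Schwarz lemma gives $\delta\le e^E\rho/r$.

By the three circles theorem, $\log\mathcal M$ is a convex function of $\log\rho$. Since $\mathcal M(2\rho)\le e^E$ and $1/\Lambda\le\log2$,
\[
 \log\mathcal M(\rho e^{1/\Lambda})\le\log\delta+\frac{E+\log(1/\delta)}{\Lambda\log2}\le\log\delta+1 .
\]
So all $|u_i|$ are at most $3\delta$ for $|\tau|\le\rho(1+1/\Lambda)$, and (i) follows from Cauchy's estimate.

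Some $|u_i|$ equals $\delta$ at a point of the circle. By (i), it is at least $\delta/2$ within angle $1/(12\Lambda)$ of that point. This arc is a fraction at least $1/(40\Lambda)$ of the circle, which gives (ii).
\end{proof}

\subsection{Climbing along a complex curve}

The fibers of a holomorphic map $\C^{n+1}\to\C^n$ have no compact components. The next result is an effective form of this fact, in which one face of the domain can moreover be avoided.

\begin{theorem}[Reaching the boundary]\label{thm:core}
Let $\Om\subset\C^{n+1}$ be a polyhedron, possibly unbounded. Let $s_*$ be one of the functions $s_j$, and $T$ an integer with $s_*\le T$ on $\Om$. Let $F\colon\Om\to\C^n$ be holomorphic with $\|F\|\le1$. There is a deterministic algorithm that returns a point $x\in\Om\setminus\Om_\ep$ with
\[
 \|F(x)-F(0)\|\le\ep\qquad\text{and}\qquad s_*(x)\ge\tfrac12 ,
\]
in time polynomial in $T$, $\log(1/\ep)$ and the bit size of $\Om$.
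\end{theorem}

Let $S$ be the sum of these three quantities. In this subsection we construct the potential and show that it can always be increased. The proof of Theorem~\ref{thm:core} is completed in the next one.

After a rational linear change of variables and a renumbering, we may assume that $\ell_j(x)=x_j$ for $j\le n+1$.

\medskip\noindent\textbf{A regular starting point.}
The functions $\beta_j(x)=x_j/(x_j+2)$, $j\le n$, have modulus less than $1$ on $\Om$. Put $h=\ep/(8n^2)$ and consider the maps $F+2\theta\beta$ for $\theta\in\{0,h,\dots,nh\}$. Each agrees with $F$ at $0$ and is within $\ep/4$ of $F$ on $\Om$.

The minor formed by the first $n$ columns of the Jacobian of $F+2\theta\beta$ at $0$ is a monic polynomial of degree $n$ in $\theta$. Its $n$th finite difference is $n!\,h^n$, so it has modulus at least $(h/2)^n$ at one of these $n+1$ values. By Lemma~\ref{lem:taylor} we can find a value at which the modulus is at least half of this. We replace $F$ by the corresponding map. From now on $\|F\|\le2$, and it suffices to achieve $\|F(x)-F(0)\|\le\ep/2$.

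\medskip\noindent\textbf{The vector field.}
Let $Z\colon\Om\to\C^{n+1}$ be the holomorphic vector field whose $j$th component is $(-1)^j$ times the minor of $DF$ obtained by deleting column $j$. Then $DF\cdot Z=0$, so $F$ is constant on the complex trajectories of $Z$. Regarding $Z$ as a derivation, define holomorphic functions on $\Om$ by
\[
 g_{jk}=\frac1{k!}\,Z^k\ell_j\qquad(1\le j\le q,\ k\ge1).
\]
They satisfy
\begin{equation}\label{eq:shift}
 Zg_{jk}=(k+1)\,g_{j,k+1},\qquad g_{j1}=Z_j\quad(j\le n+1).
\end{equation}
The trajectory through $x$ has Taylor series $x+\sum_k\gamma_k(x)\tau^k$, where $\ell_j(\gamma_k(x))=g_{jk}(x)$ for every $j$.

\begin{lemma}\label{lem:bounds}
There is an integer $A=\poly(S)$ such that $\|Z(0)\|\ge e^{-A}$ and
\[
 \|Z\|\le e^A,\qquad |g_{jk}|\le e^{kA}\qquad\text{on }\Om_{\ep/8}.
\]
For rational $x\in\Om_{\ep/4}$, the number $g_{jk}(x)$ can be computed with error $2^{-b}$ in time polynomial in $S$, $k$, $b$ and the bit size of $x$.
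\end{lemma}

\begin{proof}
The bound at $0$ was arranged above. Each point of $\Om_\eta$ is the center of a ball of radius $\eta/(2\max_j\|\ell_j\|)$ contained in $\Om_{\eta/2}$. Cauchy's estimate therefore bounds $Z$ and $DZ$ by $2^{\poly(S)}$ on $\Om_{\ep/16}$. By the existence theorem for holomorphic differential equations, the trajectory through a point of $\Om_{\ep/8}$ is defined, and stays in such a ball, for $|\tau|\le2^{-\poly(S)}$. Cauchy's estimate on this disc bounds the $g_{jk}$.

The field $Z$ can be evaluated by applying Lemma~\ref{lem:taylor} to $F$ on coordinate lines. The vector $(k+1)\gamma_{k+1}$ is the coefficient of $\tau^k$ in
\[
 Z(x+\gamma_1\tau+\dots+\gamma_k\tau^k),
\]
so Lemma~\ref{lem:taylor} computes it from the preceding ones. An error $\eta$ in $\gamma_1,\dots,\gamma_k$ changes this function by at most $2^{\poly(S)}\eta$ on a disc of radius $2^{-\poly(S)}$, and hence changes the coefficient by at most $2^{k\poly(S)}\eta$. Thus $k$ rounds lose at most $k^2\poly(S)$ bits.
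\end{proof}

\noindent\textbf{The potential.}
Put
\[
 B=2A+q\lceil\log(4/\ep)\rceil+1,\qquad W=2B,\qquad L=WT+B .
\]
Let $m\ge n+1$ be an integer, to be fixed later. Note that $B$, $W$ and $L$ do not depend on it. Set
\[
 \Lambda=16mL,\qquad \lambda=e^{-4mL},\qquad \delta=\frac1{8m},\qquad
 \Delta=\frac{\delta^2}{5760\,qm\Lambda^3},
\]
and define
\begin{equation}\label{eq:psi}
 \Psi=Ws_*+\log\|Z\|-\sum_{j=1}^q\log s_j
 +\frac1{2qm}\sum_{j=1}^q\sum_{k=1}^m\big(\lambda^2+|g_{jk}|^2\big)^{1/\Lambda}.
\end{equation}
Every summand is plurisubharmonic on $\Om$. On $\Om_{\ep/8}$ we have $e^{-\Lambda/2}\le\lambda^2+|g_{jk}|^2\le e^{\Lambda/2}$ for $k\le m$. So each power in the double sum lies in $[\frac12,2]$, and the last term of \eqref{eq:psi} lies in $[0,1]$.

\begin{lemma}\label{lem:range}
If $x\in\Om_{\ep/4}$ and $\Psi(x)\ge\Psi(0)$, then
\[
 s_*(x)\ge\tfrac12,\qquad \|Z(x)\|\ge e^{-L},\qquad \max_js_j(x)\le e^L,\qquad \Psi(x)\le\Psi(0)+L .
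\]
\end{lemma}

\begin{proof}
We have $\Psi(0)\ge W-A$. At $x$, the four terms of \eqref{eq:psi} are at most $Ws_*(x)\le WT$, $A$, $q\log(4/\ep)$ and $1$ respectively. Hence
\[
 0\le\Psi(x)-\Psi(0)\le W(s_*(x)-1)+B ,
\]
which gives the first and the last assertion. For the other two, keep the summand $\log\|Z(x)\|$, respectively $-\log s_j(x)$, and bound all the others as before.
\end{proof}

The candidates for the next point lie on the Taylor polynomial
\[
 p_x(\tau)=x+\sum_{k=1}^m\gamma_k(x)\tau^k .
\]
We look for $\tau$ in the grid
\[
 \mathcal T=\{2^i(a+b\,\ii):\ i,a,b\in\Z,\ \ |i|,|a|,|b|\le P\}.
\]

\begin{proposition}[Ascent]\label{prop:ascent}
For a suitable $P=\poly(S,m)$ the following holds. If $x\in\Om_\ep$ and $\Psi(x)\ge\Psi(0)$, then there is $\tau\in\mathcal T$ such that $y=p_x(\tau)$ satisfies
\[
 y\in\Om_{\ep/2},\qquad \|F(y)-F(x)\|\le2^{1-m},\qquad \Psi(y)\ge\Psi(x)+3\Delta .
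\]
\end{proposition}

\begin{proof}
Write $p=p_x$. Let $r$ be the largest number such that
\begin{equation}\label{eq:r}
 |g_{jk}(x)|\,r^k\le\frac{s_j(x)}{2m}\qquad\text{for all $j$ and all }1\le k\le m .
\end{equation}
Lemma~\ref{lem:bounds} gives $r\ge\ep e^{-A}/(2m)$. By Lemma~\ref{lem:range} and \eqref{eq:shift}, some $|g_{j1}(x)|$ is at least $e^{-L}/\sqrt{n+1}$, and $s_j(x)\le e^L$. Hence $r\le e^{2L}$.

For $|\tau|\le r$, \eqref{eq:r} gives $|\ell_j(p(\tau))-\ell_j(x)|\le s_j(x)/2$, so $p(\tau)\in\Om_{\ep/2}$. The polynomial $p$ agrees with the trajectory through order $m$. Thus $F\circ p-F(x)$ vanishes to order $m+1$ at $0$, and its norm is at most $4$. By the Schwarz lemma,
\begin{equation}\label{eq:drift}
 \|F(p(\tau))-F(x)\|\le2^{1-m}\qquad\text{for }|\tau|\le r/2 .
\end{equation}

\emph{Some normalized function varies at scale $r$.} Put $\sigma_{jk}=(\lambda^2+|g_{jk}(x)|^2)^{1/2}$ and
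\[
 u_{j0}=\frac{\ell_j\circ p-\ell_j(x)}{s_j(x)},\qquad
 u_{jk}=\frac{g_{jk}\circ p-g_{jk}(x)}{\sigma_{jk}}\quad(1\le k\le m).
\]
These functions vanish at $0$. On $|\tau|\le r$ they are bounded by $2e^{mA}/\lambda\le e^{6mL}$.

Choose $(j,k)$ for which \eqref{eq:r} is an equality. If $k=1$, then $r|u_{j0}'(0)|=1/(2m)=4\delta$. If $k\ge2$, comparison with \eqref{eq:r} for $k-1$ gives $r|g_{jk}(x)|\ge|g_{j,k-1}(x)|$. Moreover
\[
 r|g_{jk}(x)|=\frac{s_j(x)\,r^{1-k}}{2m}\ge\frac{\ep\,e^{-2mL}}{2m}\ge\lambda .
\]
So $r|g_{jk}(x)|\ge\sigma_{j,k-1}/\sqrt2$. Since $p'(0)=Z(x)$, equation \eqref{eq:shift} yields
\[
 r\,|u_{j,k-1}'(0)|=\frac{k\,r|g_{jk}(x)|}{\sigma_{j,k-1}}\ge1\ge4\delta .
\]
In both cases Lemma~\ref{lem:circle} applies to the whole family, with $E=6mL$. Let $\rho$ be the radius it provides, and let $\mathcal D$ be the disc in its part (i). This disc is contained in $|\tau|\le r/2$, and on it all $|u_{jk}|\le3\delta\le\frac12$.

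\emph{The mean of the potential increases.} The summand of $\Psi\circ p$ corresponding to $u_{jk}$ is $\varphi_{jk}(u_{jk})$, where
\[
 \varphi_{j0}(z)=-\log s_j(x)-\log(1+\re z),\qquad
 \varphi_{jk}(z)=\frac{(\lambda^2+|g_{jk}(x)+\sigma_{jk}z|^2)^{1/\Lambda}}{2qm}.
\]
Let $|z|\le\frac12$. Then $\partial\bar\partial\varphi_{j0}=\frac14(1+\re z)^{-2}\ge\frac19$. For $k\ge1$ write $g=g_{jk}(x)+\sigma_{jk}z$ and $c=1/\Lambda$. The triangle inequality gives
\begin{equation}\label{eq:comp}
 \tfrac12\sigma_{jk}\le(\lambda^2+|g|^2)^{1/2}\le\tfrac32\sigma_{jk},
\end{equation}
and $\lambda^{2c}\ge\frac12$. Therefore
\[
 \partial\bar\partial\varphi_{jk}
 =\frac{c\,\sigma_{jk}^2(\lambda^2+c|g|^2)(\lambda^2+|g|^2)^{c-2}}{2qm}
 \ge\frac{c^2\sigma_{jk}^2(\lambda^2+|g|^2)^{c-1}}{2qm}
 \ge\kappa:=\frac1{9qm\Lambda^2}.
\]
Thus $\varphi_{jk}(z)-\kappa|z|^2$ is subharmonic for every $k\ge0$, and so is its composition with $u_{jk}$. On the circle $|\tau|=\rho$, the mean of $\varphi_{jk}(u_{jk})$ therefore exceeds $\varphi_{jk}(0)$ by at least $\kappa$ times the mean of $|u_{jk}|^2$. The two remaining summands of $\Psi\circ p$ are subharmonic. By Lemma~\ref{lem:circle}(ii), the mean of $\Psi\circ p$ on the circle is at least
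\[
 \Psi(x)+\frac{\kappa\delta^2}{160\Lambda}=\Psi(x)+4\Delta .
\]
Choose $\tau^*$ on the circle with $\Psi(p(\tau^*))\ge\Psi(x)+4\Delta$.

\emph{Passing to the grid.} Since $\lambda\le\|Z(x)\|$, we have $\sum_{j\le n+1}\sigma_{j1}^2\le(n+2)\|Z(x)\|^2$. Hence on $\mathcal D$
\[
 \|Z\circ p-Z(x)\|\le3\delta\sqrt{n+2}\,\|Z(x)\|\le\tfrac12\|Z(x)\| .
\]
Using this, \eqref{eq:comp}, and $1+\re u_{j0}\ge\frac12$, we bound the gradients of the four terms of $\Psi\circ p$ on $\mathcal D$ by
\[
 WT,\qquad 2\sqrt{n+2},\qquad 2q,\qquad 1
\]
times $\max|u_{jk}'|\le6\Lambda\delta/\rho$. So there is $P_1=\poly(S,m)$ such that every $\tau$ with $|\tau-\tau^*|\le\rho/P_1$ lies in $\mathcal D$ and satisfies $\Psi(p(\tau))\ge\Psi(x)+3\Delta$.

The bounds on $r$ and $\rho$ give $|\log\rho|\le\poly(S,m)$. Take $i$ with $\rho/(2P_1)<2^i\le\rho/P_1$, and let $\tau$ be the point of $2^i\Z[\ii]$ nearest to $\tau^*$. It belongs to $\mathcal T$ for a suitable $P$. Together with \eqref{eq:drift}, this proves the proposition.
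\end{proof}

\subsection{Complexity of the continuation algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We have $L/\Delta=O(qm^6L^4)$, and $L=\poly(S)$ does not depend on $m$. So we can fix $m=\poly(S)$ with $m\ge n+1$ and
\begin{equation}\label{eq:m}
 (L/\Delta)\,2^{3-m}\le\ep/2 .
\end{equation}
The algorithm starts at $x=0$ and repeats the following while $x\in\Om_\ep$.
\begin{enumerate}
\item For each $\tau\in\mathcal T$, compute a point $x'\in2^{-b}\Z[\ii]^{n+1}$ whose coordinates are within $2^{1-b}$ of those of $p_x(\tau)$.
\item Replace $x$ by the first $x'$ for which numerical evaluation certifies that
\[
 x'\in\Om_{\ep/4},\qquad \|F(x')-F(x)\|\le2^{3-m},\qquad \Psi(x')\ge\Psi(x)+\Delta .
\]
\end{enumerate}

We check that a fixed precision $b=\poly(S)$ suffices. By Lemma~\ref{lem:bounds} and Cauchy's estimate, $F$, $Z$ and $\Psi$ have derivatives bounded by $2^{\poly(S)}$ on the part of $\Om_{\ep/4}$ where $\|Z\|\ge e^{-L}/4$. There they can be evaluated to any polynomial number of bits in polynomial time. Candidates outside $\Om_{\ep/4}$ are discarded by an exact test, and those whose computed value of $\|Z\|$ is below $e^{-L}/2$ are discarded as well.

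The point $y$ of Proposition~\ref{prop:ascent} has $\|Z(y)\|\ge e^{-L}$, by Lemma~\ref{lem:range}. For suitable $b$, its rounding $x'$ is therefore not discarded, and satisfies $\|F(x')-F(x)\|\le2^{2-m}$ and $\Psi(x')\ge\Psi(x)+2\Delta$. These margins allow the certification, so step 2 always succeeds.

Every iterate lies in $\Om_{\ep/4}$ and satisfies $\Psi\ge\Psi(0)$. By Lemma~\ref{lem:range} there are at most $L/\Delta$ iterations, and the last point has $s_*\ge\frac12$. By \eqref{eq:m}, the total change in $F$ is at most $\ep/2$. Each iteration moves $x$ by at most $2^{\poly(S)}$, so all iterates have polynomial bit size and each iteration takes polynomial time.
\end{proof}

We next cross one link of a chain. Here the polyhedron may still be unbounded.

\begin{proposition}\label{prop:link}
Let $\Om\subset\C^n$ be a polyhedron, let $t_0\ne t_1$ be rational, and let $V$ be the open disc with center $t_1$ and radius $2|t_1-t_0|$. Let $H\colon V\times\Om\to\C^n$ be holomorphic with $\|H\|\le1$. In time polynomial in $\log(1/\ep)$ and the bit sizes of $\Om,t_0,t_1$, one can find $x\in\Om$ such that
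\[
 \|H(t,x)-H(t_0,0)\|\le\ep
\]
holds either for $t=t_1$, or for some $t\in V$ with $x\notin\Om_\ep$.
\end{proposition}

\begin{proof}
Let $T'=\lceil2\log(2/\ep)\rceil$. Consider the polyhedron of all $(u,x)\in\C\times\Om$ at which the two further functions
\[
 s_*=1-2\re u,\qquad s'=1+\re u/T'
\]
are positive. On it $s_*\le1+2T'$. Define
\[
 F(u,x)=H\big(t_1+(t_0-t_1)e^u,\ x\big).
\]
Since $|e^u|<e^{1/2}<2$, this map is well defined. By Cauchy's estimate in $t$, the black box for $H$ provides one for $F$.

Apply Theorem~\ref{thm:core} with accuracy $\ep/2$. The point $(u,x)$ obtained has $s_*\ge\frac12$, so either $x\notin\Om_{\ep/2}$ or $s'<\ep/2$. In the first case we are done. In the second, $\re u\le-T'/2$, and the Schwarz lemma gives
\[
 \|F(u,x)-H(t_1,x)\|\le|e^u|\le\ep/2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\Om$ is bounded, we can compute an integer $M\ge1$ of polynomial bit size with $s_j\le M$ on $\Om$ for all $j$. We construct points $x_i\in\Om_{\ep/2}$ with $\|H(t_i,x_i)\|\le i\ep/\nu$, starting from $x_0=0$.

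Given $x_{i-1}$, translate it to the origin and divide each $s_j$ by $s_j(x_{i-1})$. Apply Proposition~\ref{prop:link} to the link from $t_{i-1}$ to $t_i$, with accuracy at most $\ep/(2\nu M)$. Let $x$ be the result, in the original coordinates. If $x\notin\Om_\ep$, then (b) holds and we stop. Otherwise every rescaled $s_j(x)$ is at least $\ep/M$, so the proposition holds with $t=t_i$.

Round $x$ to a point $x_i\in\Om_{\ep/2}$, changing $H(t_i,\cdot)$ by at most $\ep/(2\nu)$. By Cauchy's estimate this needs a polynomial number of bits that does not depend on $i$. Thus bit sizes do not grow along the chain. If we never stop early, then $x_\nu$ satisfies (a).
\end{proof}

\section{Deterministic Algorithms for Systems of Equations}\label{sec:det}

We begin with two classical existence theorems for holomorphic maps.

\begin{theorem}[Minimum modulus and Rouch\'e]\label{thm:min}
Let $\Om\subset\C^n$ be a bounded polyhedron and let $\Phi\colon\Om\to\C^n$ be holomorphic with $\|\Phi\|\le1$. The following can be done deterministically, in time polynomial in $\log(1/\ep)$ and the bit size of $\Om$.
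\begin{enumerate}
\item[\rm(a)] Find $x\in\Om$ such that either $\|\Phi(x)\|\le\ep$, or else $x\notin\Om_\ep$ and $\|\Phi(x)\|\le\|\Phi(0)\|+\ep$.
\item[\rm(b)] Find $x\in\Om$ with $\|\Phi(x)\|\le\ep$, given a holomorphic $G\colon\Om\to\C^n$ with $\|G\|\le1$ and $G(0)=0$ such that $\|G\|\ge\ep$ and $\|\Phi-G\|\le(1-\ep)\|G\|$ on $\Om\setminus\Om_\ep$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U$ be the disc $|t|<\omega$, where $\omega=1+\ep/2$.

(a) The points $\omega-2^i\ep/2$, $i=0,1,\dots$, with the first nonpositive one replaced by $0$, form a chain in $U$ from $1$ to $0$ with $O(\log(1/\ep))$ links. Apply Theorem~\ref{thm:main} to $H=(\Phi(x)-t\Phi(0))/3$ with accuracy at most $\ep/6$. In its alternative (b) we get $\|\Phi(x)\|\le\omega\|\Phi(0)\|+\ep/2\le\|\Phi(0)\|+\ep$.

(b) The points $\omega(1-(2/3)^i)$, with the first one that is at least $1$ replaced by $1$, form a chain from $0$ to $1$ with $O(\log(1/\ep))$ links. Let $H=(G+t(\Phi-G))/4$. On $U\times(\Om\setminus\Om_\ep)$ we have
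\[
 4\|H\|\ge\big(1-\omega(1-\ep)\big)\|G\|\ge\ep^2/2 .
\]
So Theorem~\ref{thm:main} with accuracy $\ep^2/16$ ends in its alternative (a).
\end{proof}

\begin{remark}
Part (a) inverts any polynomial map whose properness is known quantitatively. An example is the additive inverse eigenvalue problem~\cite{Fri}: given a rational complex matrix $M$ and a monic polynomial $\chi$, find $x$ such that $M+\diag(x)$ has characteristic polynomial $\chi$. Let $\Phi(x)$ be the difference of the two coefficient vectors. If $\|\Phi(x)\|\le\|\Phi(0)\|+1$, the eigenvalues of $M+\diag(x)$ are at most exponential in the input size. By Gershgorin's theorem so is $\|x\|$. On a large enough cube only the first alternative of (a) can therefore occur, and the problem is solved to residual $\ep$ in polynomial time.
\end{remark}

For the systems of Smale's problem no properness hypothesis is needed, because a point that escapes to infinity also has a small normalized residual. The same idea applies in logarithmic coordinates, where the degree enters only through its logarithm.

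\begin{theorem}[Polynomial systems]\label{thm:poly}
There are deterministic algorithms for the following tasks.
\begin{enumerate}
\item[\rm(a)] Given a black box for $f\in\hd$ with $\|f\|\le1$, find $x\ne0$ with $\|f(x/\|x\|)\|\le\ep$, in time $\poly(n,D,\log(1/\ep))$.
\item[\rm(b)] In the real-number model, given $f\in\hd\setminus\Sigma$ with $\|f\|=1$, find an approximate zero of $f$, in time polynomial in $N$ and $\log(1/\dist(f,\Sigma))$.
\item[\rm(c)] Let $\mathcal A\subset\Z^n$ be finite and not contained in an affine hyperplane. Let $f_i=\sum_{a\in\mathcal A}c_{ia}X^a$, $i=1,\dots,n$, with nonzero $c_{ia}\in\mathbb Q[\ii]$. Find $z\in\mathbb Q[\ii]^n$ such that $(e^{z_1},\dots,e^{z_n})$ is an exact zero of a system with support in $\mathcal A$ and coefficients satisfying $|c'_{ia}-c_{ia}|\le\ep|c_{ia}|$. The time is polynomial in $\log(1/\ep)$ and the bit size of the input, with exponents written in binary.
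\end{enumerate}
\end{theorem}

\begin{proof}
(a) Put $R=4/\ep$ and $M=(2nR)^D$. Since $|f_i(x)|\le\|f_i\|\,\|x\|^{d_i}$, the map $\Phi(y)=f(1,Ry)/M$ has norm at most $1$ on the cube. Apply Theorem~\ref{thm:min}(a) with accuracy at most $\ep/M$, and put $x=(1,Ry)$. Either $\|f(x)\|\le\ep$, or $\|x\|\ge R/2$ and $\|f(x)\|\le2$. As $\|x\|\ge1$, we have $\|f(x/\|x\|)\|\le\|f(x)\|/\|x\|\le\ep$ in both cases.

(b) Write $\varrho=\dist(f,\Sigma)\le1$. Let $x$ be the output of (a), scaled to norm $1$, and put
\[
 g=f-\diag(\langle\cdot,x\rangle^{d_i})f(x).
\]
Then $g(x)=0$ and $\|f-g\|\le\ep$. The condition number theorem~\cite[Ch.~16]{Cond} says that $\|h\|/\mu(h,\zeta)$ is the distance from $h$ to the systems having $\zeta$ as a singular zero. In particular $\mu(h,\zeta)\le\|h\|/\dist(h,\Sigma)$.

If $\ep\le\varrho/2$, it follows that $\mu=O(1/\varrho)$ at every zero of every system on the segment from $g$ to $f$. By \eqref{eq:length}, the algorithm of~\cite{BC} continues $x$ to an approximate zero of $f$ in $1+O(D^{3/2}\ep/\varrho^2)$ steps. We try $\ep=2^{-2^i}$ for $i=1,2,\dots$, and abandon this last continuation whenever it needs more than two steps. We succeed with $\log(1/\ep)=O(\log(2D/\varrho))$.

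(c) Multiplying by a monomial, assume $0\in\mathcal A$. Choose rationals $C\ge\max(1,\sum_{i,a}|c_{ia}|)$ and $0<\gamma\le\min(1,\min_{i,a}|c_{ia}|)$ of polynomial size, and an integer $R\ge2\log(3C/(\ep\gamma))$ of polynomial magnitude. The functions
\[
 s_a(z)=1-\re(a\cdot z)/R,\qquad a\in\mathcal A\setminus\{0\},
\]
define a polyhedron $\Om$, because $\mathcal A$ spans. On $\{|t|<2\}\times\Om$ the map
\[
 H(t,z)=\frac{f(e^z)-t\,f(1,\dots,1)}{3^{R+1}C}
\]
has norm at most $1$, and $H(1,0)=0$. It can be evaluated in polynomial time, since $\re(a\cdot z)<R$.

Proposition~\ref{prop:link}, with $t_0=1$, $t_1=0$ and accuracy at most $\ep\gamma/(3^{R+1}C)$, gives a point $z$ with one of two properties. Either $\|f(e^z)\|\le\ep\gamma$, or $\|f(e^z)\|\le3C$ and $\re(a\cdot z)\ge R/2$ for some $a$. Let $a\in\mathcal A$ maximize $|e^{a\cdot z}|$. This maximum is at least $1$, and at least $e^{R/2}$ in the second case. In both cases
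\[
 |f_i(e^z)|\le\ep\,|c_{ia}e^{a\cdot z}|\qquad\text{for all }i .
\]
Replacing $c_{ia}$ by $c_{ia}-f_i(e^z)e^{-a\cdot z}$ makes $e^z$ a zero.
\end{proof}

\begin{remark}
The condition-based bound of~\cite{BC} is polynomial in the condition number of $f$, whereas (b) is logarithmic in the inverse distance to $\Sigma$. Part (c) covers, for $n=1$, all lacunary polynomials. It does not cover systems whose equations have arbitrary different supports, since escape to infinity may then solve only some of the equations.
\end{remark}

\section{Following a Prescribed Path}\label{sec:hard}

The algorithms above return some zero, not the one at the end of a given real path. We now show that this distinction is essential. Take all $d_i=2$ and let
\[
 g=(X_0X_1,\dots,X_0X_n),\qquad e_0=(1,0,\dots,0).
\]
Up to scaling, this is the starting pair proposed by Shub and Smale~\cite{SS} and used in~\cite[Section~3]{ABBCS}. Let $\zeta_t$ be the continuation of $e_0$ along $h_t=(1-t)g+tf$, $0\le t\le1$.

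\begin{theorem}[The endpoint of a linear homotopy]\label{thm:hard}
Given a quadratic system $f$ with coefficients in $\Z[\ii]$, it is {\rm PSPACE}-hard to compute the affine coordinates of $\zeta_1$ with error at most $\frac12$. This holds under the promise that $\zeta_t$ is defined on $[0,1]$, lies in the chart $X_0\neq0$, and has $\log\mu(h_t,\zeta_t)$ bounded by a polynomial in the input size.
\end{theorem}

For real homotopies to Brouwer fixed points and Nash equilibria, results of this kind are due to Goldberg, Papadimitriou and Savani~\cite{GPS}. A complex path cannot turn back in $t$, and we encode the computation in monodromy instead. We use the following known fact; see Eppstein~\cite{Epp}. Given a reversible circuit $\mathcal C$ made of NOT, controlled-NOT and Toffoli gates, an input $\beta$, and an integer $M$ in binary, it is PSPACE-hard to compute the iterate $\mathcal C^M(\beta)$.

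\begin{proof}[Proof of Theorem~\ref{thm:hard}]
In this proof we use the maximum norm.

\emph{One turn applies the circuit.} Let there be $J$ gates. Gate $j$ flips bit $l(j)$ if all the bits in a set $I_j$ equal $1$, where $|I_j|\le2$ and $l(j)\notin I_j$. Represent the bit values $0,1$ by $y_l=1,-1$, and put $c_j(y)=\prod_{l\in I_j}(1-y_l)/2$. Let $a_j$ be the continuous $1$-periodic function equal to $e^{2\pi\ii J\theta}$ on $[\frac{j-1}J,\frac jJ]$ and to $1$ on the rest of $[0,1]$. Consider the equations
\begin{equation}\label{eq:bits}
 y_l^2-1-\sum_{j:\,l(j)=l}\big(a_j(\theta)-1\big)c_j(y)=0 .
\end{equation}
Start at $\theta=0$ from the code of $\beta$. During the $j$th time slot all coordinates except $y_{l(j)}$ stay at $\pm1$. If $c_j=0$ that coordinate is also constant, and if $c_j=1$ it makes half a turn around the unit circle. We obtain a continuous solution $y^0(\theta)$, and $y^0(M)$ is the code of $\mathcal C^M(\beta)$.

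Along this solution the Jacobian in $y$ is $2\diag(y)(I-Y)$, where $\|Y\|\le1$ and $Y^2=0$ because $l(j)\notin I_j$. Its inverse has norm at most $1$.

Replace each $a_j(\theta)$ by $\alpha_j(w)$, where $w=e^{2\pi\ii\theta}$ and $\alpha_j$ is a Laurent polynomial over $\mathbb Q[\ii]$ with $\alpha_j(1)=1$ and uniform error at most $\eta$. As $a_j$ is $2\pi J$-Lipschitz, such a polynomial is obtained in time $\poly(J/\eta)$ by rounding a Fej\'er mean and adjusting its constant term. The equations and their Jacobian change by at most $J\eta$ at $y^0(\theta)$. Take $\eta$ a small multiple of $J^{-4}$. Lemma~\ref{lem:perturb} below, with $\Gamma=O(J)$, gives a continuous solution of the new equations. It coincides with $y^0$ at integer $\theta$, and its inverse Jacobian has norm $O(J)$.

\emph{A clock with $M$ turns.} For $\tau\in[0,1]$ put $v=(1+\ii\tau)/(1-\ii\tau)$ and $w=v^{4M}$. Then $\theta=\frac{4M}\pi\arctan\tau$ runs from $0$ to $M$. Introduce $v$ and $v^{-1}$ as unknowns through
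\[
 (1-\ii\tau)v=1+\ii\tau,\qquad (1+\ii\tau)v^{-1}=1-\ii\tau .
\]
Compute $w^{\pm1}$ by repeated squaring, then the $\alpha_j(w)$ and the left sides of the equations, with one new unknown for each arithmetic operation.

This produces a square system $E(\tau,y)=0$ of polynomial size and total degree at most $2$, where $y$ now denotes all the unknowns. It has a solution path $y(\tau)$ bounded by $2^{\poly}$. The auxiliary unknowns form a triangular block of the Jacobian, with diagonal entries of modulus at least $1$. Eliminating them leaves the Jacobian of the previous step. Hence $\|(D_yE)^{-1}\|$ and $\|\dot y\|$ are also bounded by $2^{\poly}$ along the path. The point $y(0)$ is rational of polynomial size. After translating $y$ and multiplying $E$ by a constant matrix, we may assume that $y(0)=0$ and $D_yE(0,0)=I$.

\emph{The linear homotopy.} In the chart $X_0=1$, with coordinates $(\tau,y)$, let
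\[
 f=(\tau-1,\ \Theta E(\tau,y)),
\]
homogenized to degree $2$, where $\Theta\ge1$ is a large integer that clears the denominators. The first equation of $h_t=0$ says that $\tau=t$. After division by $1-t+t\Theta\ge1$, the others become
\[
 G_t(y):=(1-\xi)y+\xi E(t,y)=0,\qquad \xi=\frac{t\Theta}{1-t+t\Theta}\in[0,1].
\]
At the point $y(t)$ we have
\[
 G_t=(1-\xi)\,y(t),\qquad DG_t-D_yE=(1-\xi)(I-D_yE).
\]
If $t\ge\Theta^{-1/2}$, then $1-\xi\le\Theta^{-1/2}$. If $t\le\Theta^{-1/2}$, then $y(t)$ and $I-D_yE(t,y(t))$ have norm at most $2^{\poly}\Theta^{-1/2}$. In both cases the two displayed quantities have norm at most $2^{\poly}\Theta^{-1/2}$, with a polynomial that does not depend on $\Theta$.

For a suitable $\Theta$ of polynomial bit size, Lemma~\ref{lem:perturb} therefore gives a continuous path of regular zeros of $G_t$. It equals $y(t)$ at $t=0$ and at $t=1$, where $G_t(y(t))=0$. This path is $\zeta_t$. The affine Jacobian of $h_t$ is block triangular along it, with inverse bounded by $2^{\poly}$, so $\mu(h_t,\zeta_t)\le2^{\poly}$. Finally, the coordinates of $\zeta_1$ that represent bits lie in $\{0,\pm2\}$. They vanish exactly at the positions where $\mathcal C^M(\beta)$ agrees with $\beta$.
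\end{proof}

\begin{lemma}\label{lem:perturb}
Let $G_t$ be a continuous family of square polynomial maps, $y(t)$ a continuous path, and $\Gamma\ge1$. Suppose that, for every $t$, $\|DG_t(y(t))^{-1}\|\le\Gamma$, that $DG_t$ is $\Gamma$-Lipschitz on the unit ball about $y(t)$, and that $\|G_t(y(t))\|\le1/(4\Gamma^3)$. Then $G_t$ has a zero $\hat y(t)$, depending continuously on $t$, with
\[
 \|\hat y(t)-y(t)\|\le\frac1{2\Gamma^2},\qquad \|DG_t(\hat y(t))^{-1}\|\le2\Gamma .
\]
Moreover $\hat y(t)=y(t)$ whenever $G_t(y(t))=0$.
\end{lemma}

\begin{proof}
On the closed ball of radius $1/(2\Gamma^2)$ about $y(t)$, the map
\[
 y\mapsto y-DG_t(y(t))^{-1}G_t(y)
\]
has derivative of norm at most $\frac12$. It moves the center by at most half the radius, so it is a contraction of this ball. Its unique fixed point depends continuously on $t$, and the bound on the inverse follows from the Neumann series.
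\end{proof}

\end{document}
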